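\documentclass[12pt,letterpaper,leqno]{amsart}
\usepackage{amssymb,amsfonts,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\hm}{h_{\mathrm{m}}}
\newcommand{\jy}{\langle y\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\dist}{dist}
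\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Non-Markovian NLS from Resonant $N$-Body Quantum]{The Rigorous Derivation of the 3D Non-Markovian NLS from Resonant Quantum Many-body Evolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ bosons in $\R^3$ whose radial, very short range pair potential consists of a core behind a repulsive barrier. Apart from size bounds the core is arbitrary, and it may be attractive enough to hold two-body states at the energy of the gas. We determine all mean-field limits of this class. The condensate solves a nonlinear Schr\"odinger equation with memory, of the type proposed by K\"ohler and Burnett. Its kernel is the Fourier transform of a finite measure, which is read off from the energy dependent scattering length, and every finite measure occurs. A point mass gives the coupled atom-molecule equations. The particles that leave the condensate form a second condensate of bound pairs, so propagation of chaos holds weakly and fails in trace norm. The result is global in time and assumes no stability of the $N$-body Hamiltonian. The key is a stability of matter estimate for a Hamiltonian with an added three-body repulsion, and a tunnelling estimate showing that the evolution does not feel this repulsion.
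\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In experiments on Bose-Einstein condensates, the force between the atoms is tuned by moving a two-body bound state towards the energy of the colliding atoms. Attractive condensates are made in this way \cite{Cornish}. When the bound state comes very close to that energy, the condensate exchanges particles coherently with a gas of diatomic molecules \cite{Donley,Zhang}. The cubic nonlinear Schr\"odinger equation (NLS) conserves the number of atoms and cannot describe this. Our purpose is to derive, from the $N$-body Schr\"odinger equation with an ordinary pair potential, the equation that replaces it.

Let $h=-\Delta+\omega^2|x|^2$ on $\R^3$, with $\omega\geq0$. We consider $\psi_N(t)=e^{-itH_N}\psi_N(0)\in L^2_s(\R^{3N})$, where
\begin{equation}\label{E:H}
H_N=\sum_{j=1}^N h_{x_j}+\sum_{1\leq i<j\leq N}W_N(x_i-x_j),
\end{equation}
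and we denote by $\gamma_N^{(k)}(t)$ its $k$-th marginal density, normalized to have trace one. In the variables $X=(x_1+x_2)/2$ and $y=x_1-x_2$, the Hamiltonian of one pair is $\hm+\fh+\frac12\omega^2|y|^2$, where
\[
\hm=-\tfrac12\Delta_X+2\omega^2|X|^2,\qquad \fh=-2\Delta_y+W_N(y).
\]

In the usual derivations, $W_N$ enters the limit through a single number, and the condensate obeys $i\partial_t\phi=h\phi+b|\phi|^2\phi$. Near a resonance, a collision lasts as long as the motion of the condensate. For this regime K\"ohler and Burnett \cite{KB,KGB} obtained, by truncating a cumulant expansion, a \emph{non-Markovian} NLS in which $b$ is replaced by the time dependent two-body transition matrix. In our scaling it reads
\begin{equation}\label{E:NLS}
i\partial_t\phi=h\phi-i\,\overline{\phi}\int_0^t m(t-\tau)\,e^{-i(t-\tau)\hm}\phi^2(\tau)\,d\tau,
\qquad m(t)=\int_\R e^{-i\lambda t}d\mu(\lambda),
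\end{equation}
with $\mu$ a finite positive measure. Equivalently,
\begin{equation}\label{E:system}
i\partial_t\phi=h\phi+\overline\phi\,\chi,\qquad
i\partial_t\zeta_\lambda=(\hm+\lambda)\zeta_\lambda+\phi^2,\qquad
\chi=\int\zeta_\lambda\,d\mu(\lambda),
\end{equation}
with $\zeta_\lambda(0)=0$. Here $\zeta_\lambda$ describes molecules of internal energy $\lambda$, and the conserved mass is $\|\phi\|_{L^2}^2+\int\|\zeta_\lambda\|_{L^2}^2d\mu$. When $\mu$ is a point mass, \eqref{E:system} is the atom-molecule system of \cite{DKH,Timmermans} without its background cubic terms. It is also the system of second harmonic generation.

We treat potentials with a core of radius $r$ behind a barrier of radius $R$. This is the usual picture of a shape resonance.

\begin{definition}\label{D:shield}
Let $M,K\geq2$. A sequence $W_N$ of bounded, real, radial functions is \emph{$(M,K)$-shielded} if, for all large $N$, there are $0<R\leq N^{-K}$ and $0<r\leq R^4$ such that:

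(W1) $W_N=0$ for $|y|>R$, \ $2\leq|y|^2W_N\leq M$ for $r\leq|y|\leq R$, \ and $|W_N|\leq N^Mr^{-2}$ for $|y|<r$.

(W2) $\fh\geq-N^M$ on $L^2(\R^3)$.

(W3) Let $G$ be the radial solution of $\fh G=0$ in $\{|y|>r\}$ that equals $c/|y|$ for $|y|\geq R$, with $c>0$ fixed by $\int_{r<|y|<2r}G^2=1$. Then $c^2\leq M/N$.
\end{definition}

Condition (W3) concerns only the barrier. The number $c$ is the amplitude for tunnelling out of the core, and $c\sim N^{-1/2}$ is the mean-field scaling. Condition (W2) excludes deeply bound pairs. Neither the sign nor the shape of the core is prescribed.

For $\im z>0$, let $u$ be the regular radial solution of $\fh u=zu$ in the ball $B_R$. The \emph{energy dependent scattering length} $\fa_N(z)$ is the number for which $u$ and $1-\fa_N(z)/|y|$ have the same logarithmic derivative at $|y|=R$. At $z=0$ this prescription gives the usual scattering length. We write $\|f\|_{\Sigma^k}=\|f\|_{H^k}+\|(\omega|x|)^kf\|_{L^2}$.

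\begin{theorem}[Main Theorem]\label{T:main}
For every $M$ there is a $K_0(M)$ with the following property. Let $W_N$ be $(M,K)$-shielded with $K\geq K_0(M)$, and assume that $N\fa_N(z)$ converges for every $z$ with $\im z>0$. Then there is a finite positive measure $\mu$ on $\R$ such that
\begin{equation}\label{E:T}
\lim_{N\to\infty}8\pi N\fa_N(z)=\int_\R\frac{d\mu(\lambda)}{z-\lambda}.
\end{equation}
Suppose that the initial datum satisfies:

(a) $\|\psi_N(0)\|_{L^2}=1$;

(b) $\Tr\big|\gamma_N^{(1)}(0)-|\phi_0\rangle\langle\phi_0|\big|\to0$ for some $\phi_0\in\Sigma^1$;

(c) $\langle\psi_N(0),\sum_jh_{x_j}\psi_N(0)\rangle\leq N^M$.

\noindent Let $\phi$ be the global solution of \eqref{E:NLS} with $\phi(0)=\phi_0$. Then for all $t\geq0$, all $k\geq1$ and every compact operator $A$ on $L^2(\R^{3k})$,
\begin{equation}\label{E:atoms}
\lim_{N\to\infty}\Tr A\Big(\gamma_N^{(k)}(t)-|\phi(t)\rangle\langle\phi(t)|^{\otimes k}\Big)=0.
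\end{equation}
The remaining particles form a condensate of pairs: if $\Pi$ is multiplication by $\one(|x_1-x_2|\leq R)$, there are $\zeta_N(t)\in L^2(\R^6)$ such that
\begin{equation}\label{E:molecules}
\Tr\Big|N\,\Pi\gamma_N^{(2)}(t)\Pi-|\zeta_N(t)\rangle\langle\zeta_N(t)|\Big|\to0,
\qquad\|\zeta_N(t)\|_{L^2}^2\to1-\|\phi(t)\|_{L^2}^2 .
\end{equation}
The same statements hold along subsequences.
\end{theorem}

The function $\zeta_N$ is given by \eqref{E:systemN} below. The second equation in \eqref{E:system} yields
\[
\|\phi(t)\|_{L^2}^2=1-\mu(\R)\|\phi_0\|_{L^4}^4\,t^2+o(t^2)\qquad\text{as }t\to0.
\]
So, whenever $\mu\neq0$, a positive fraction of the particles binds into pairs, even from the datum $\phi_0^{\otimes N}$. In that case \eqref{E:atoms} cannot be upgraded to the trace norm, and no cubic NLS with a real coupling constant describes the limit.

Our second theorem says that \eqref{E:NLS} is exactly the list of limits of shielded potentials.

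\begin{theorem}[Classification]\label{T:class}
(i) If $K\geq K_0(M)$, every $(M,K)$-shielded sequence has a subsequence along which \eqref{E:T} holds for some finite positive measure $\mu$.

(ii) For every finite positive measure $\mu$ on $\R$ there is an $M$ such that, for each $K\geq K_0(M)$, some $(M,K)$-shielded sequence satisfies \eqref{E:T}.
\end{theorem}

We now describe earlier work. For repulsive potentials, the 3D Gross-Pitaevskii equation was derived by Erd\H{o}s, Schlein, \& Yau \cite{ESY}; see \cite{BOS} for a rate. For attractive potentials the central difficulty is stability of matter. Chen \& Holmer \cite{CH}, whose paper is our starting point, proved such an estimate in 2D for $W_N=N^{2\beta-1}V(N^\beta\cdot)$ with $\beta<1/6$, and used it to derive the focusing cubic NLS. They pointed to resonances as the source of the attraction and asked in which settings the mean-field description is valid. The range of $\beta$ was enlarged by Lewin, Nam, \& Rougerie \cite{LNR} and by Nam \& Napi\'orkowski \cite{NN}. Bo{\ss}mann, Dietze, \& Nam \cite{BDN} removed the stability condition for $\beta<3/2$, and Reichmann \cite{Reichmann} treated all $\beta$ and some exponential scalings under that condition. In 3D, attractive or partly attractive potentials were considered in \cite{Pickl,Chong,JP}. In all these works the limit is a cubic NLS and no macroscopic number of molecules forms. For rigorous results on Feshbach resonances in the two-body problem, see \cite{CCFT}. We know of no earlier derivation of \eqref{E:NLS}, or of the atom-molecule system, from \eqref{E:H}.

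The limits of our result should be stated as well. The range $R$ is a high negative power of $N$, so the barrier contributes no background cubic term, and the Gross-Pitaevskii range $R\sim1/N$ is not covered. The resonances are those of a single potential, not of a two-channel Hamiltonian. We give no rate of convergence.

The main obstacle is that (W2) says nothing about three or more particles. When they all lie in each other's cores they may bind with energy of order $r^{-2}$ or more, so the energy of $H_N$ gives no useful a priori bound. We therefore add a three-body repulsion at the scale of the core, and then show that the evolution does not notice it. For $n$ particles put $y_{ij}=x_i-x_j$ and
\[
\varrho_{ijk}^2=\tfrac12\big(|y_{ij}|^2+|y_{ik}|^2+|y_{jk}|^2\big),\qquad
V_3=N^{M+1}r^{-2}\sum_{i<j<k}\one(\varrho_{ijk}\leq3Lr).
\]
Let $H$ be the operator \eqref{E:H} for $n$ particles, with the same $W_N$, and let $\widetilde H=H+V_3$.

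\begin{theorem}\label{T:energy}
There are $L$ and $C$, depending only on $M$, such that the following holds for $K\geq K_0(M)$, large $N$ and $3\leq n\leq2N$. On $L^2(\R^{3n})$,
\[
\cK:=\widetilde H+R^{-4/5}\geq0 .
\]
For every $\Psi$ in the spectral subspace $\cS=\Ran\one(\cK\leq R^{-9/10})$,
\begin{equation}\label{E:shield}
\|V_3\Psi\|\leq N^CR^{1/20}\|\Psi\|,\qquad
\|e^{-itH}\Psi-e^{-it\widetilde H}\Psi\|\leq|t|N^CR^{1/20}\|\Psi\| .
\end{equation}
\end{theorem}

Two features of this theorem matter. First, the lower bound beats $R^{-1}$, which is the energy needed to distort the tail of a pair at the edge of the barrier. This gain lets us identify the coupling between atoms and molecules. Second, \eqref{E:shield} holds because a third particle approaching a pair meets the barriers of \emph{both} its members. Thus pairs form in times of order one, while triples do not.

\subsection{Organization of the paper}

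We prove Theorem \ref{T:energy} in \S\ref{S:energy}. In \S\ref{S:two} we describe the inside of the barrier by a Robin problem, as in the $R$-matrix theory of Wigner \& Eisenbud \cite{WE}. In \S\ref{S:stab} we prove the lower bound by giving each pair a ball whose radius depends on the other particles, an idea that goes back to Dyson \cite{Dyson}; see also \cite{LY}. In \S\ref{S:shield} we prove \eqref{E:shield} with Agmon weights \cite{Agmon}, and in \S\ref{S:coupling} we identify the coupling.

Theorems \ref{T:main} and \ref{T:class} are proved in \S\ref{S:derivation}. We do not use the BBGKY hierarchy. Instead we count the particles outside the two condensates, in the spirit of \cite{RS,Pickl,BOS}. The cores in Theorem \ref{T:class}(ii) imitate Stieltjes strings \cite{KK}.

\section{Stability of Matter / Energy Estimates for Resonant Quantum Many-body System}\label{S:energy}

We write $W=W_N$. In this section $A\lesssim B$ means $A\leq CB$ and $A\prec B$ means $A\leq N^CB$, with $C$ depending only on $M$. Only finitely many exponents $C$ occur in the paper. We take $K_0(M)$ so large that $N^CR^{1/100}\to0$ for all of them, and $N$ is always large. We set
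\[
\jy=|y|+r,\qquad E=R^{-9/10},\qquad \theta_\rho(y)=\theta(|y|/\rho),
\]
where $0\leq\theta\leq1$ is smooth, equals $1$ on $[0,\frac12]$ and is supported in $[0,1)$. By (W1),
\begin{equation}\label{E:yW}
\|\jy W\|_{L^2}^2\lesssim R .
\end{equation}

\subsection{The Two-body Problem}\label{S:two}

\begin{lemma}\label{L:G}
Let $\epsilon(\rho)=(r/\rho)^{1/10}+\rho^{1/2}$. Then $G>0$, $|\nabla G|\lesssim G/|y|$, and for $2r\leq\rho\leq1$,
\[
\|G\|_{L^2(\rho/2<|y|<\rho)}\lesssim\epsilon(\rho),\qquad
\|G\|_{L^2(r<|y|<1)}\lesssim1,\qquad
\int_{|y|>R/20}\frac{G^2}{|y|^2}\lesssim\frac1R .
\]
\end{lemma}

\begin{proof}
Put $s=|y|$, $Y=-sG'/G$ and $\tau=\log(R/s)$. Then $Y(0)=1$ and $dY/d\tau=\frac12s^2W+Y-Y^2$ for $r\leq s\leq R$. By (W1), $1\leq Y\lesssim1$, so $G$ does not vanish. Also $dY/d\tau\geq1/25$ when $1\leq Y\leq8/5$, so $Y\geq8/5$ for $\tau\geq15$. The normalization of $G$ now gives $G\lesssim r^{-3/2}(r/s)^{8/5}$ on $[r,R]$. Moreover $G\lesssim c/s$ for $s\geq R/20$. The claims follow by integration.
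\end{proof}

We use the quadratic forms
\[
Q_\rho(u)=\int_{B_\rho}\big(2|\partial_{|y|}u|^2+W|u|^2\big),\qquad
\fq(u)=Q_R(u)+\frac2R\int_{\partial B_R}|u|^2 .
\]
They contain only the radial derivative. Their value at $u$ is therefore the mean, over $e\in S^2$, of their values at the radial functions $u(|y|e)$. Hence it suffices to prove the quadratic inequalities below for radial $u$, and constructions made for radial $u$ are applied to a general $u$ ray by ray.

For radial $u$ define
\[
\xi=u(r)/G(r),\qquad U=u\ \text{ on }B_r,\qquad U=\xi G\ \text{ on }\R^3\setminus B_r .
\]
Since $\fh G=0$ and $G'(R)+G(R)/R=0$, integration by parts gives, for $2r\leq\rho\leq1$,
\begin{equation}\label{E:IMS}
\fq(\theta_\rho U)=\fq(U)+2|\xi|^2\int_{B_R}|\nabla\theta_\rho|^2G^2,\qquad
Q_\rho(\theta_\rho U)=\fq(U)+2|\xi|^2\int_{\R^3}|\nabla\theta_\rho|^2G^2 .
\end{equation}

Let $\sL$ be the operator associated with $\fq$ on the radial functions in $L^2(B_R)$. It is $\fh$ with the boundary condition $u'+u/R=0$. Let $\lambda_j$ be its eigenvalues, which are simple, and $e_j$ real normalized eigenfunctions. Put
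\[
q(u)=-8\pi N^{1/2}R\,u(R),\qquad g_j=q(e_j),\qquad P=\one\big(\sL\leq(NR)^{-1}\big),
\]
\[
g=\sum_{\lambda_j\leq(NR)^{-1}}g_je_j,\qquad \mu_N=\sum_{\lambda_j\leq(NR)^{-1}}g_j^2\,\delta_{\lambda_j}.
\]
The space $\Ran P$ holds the internal states of a molecule, and $q(u)=\langle g,u\rangle$ on it.

\begin{lemma}\label{L:Robin}
There is a $C_1\lesssim1$ such that $\fq_+(u):=\fq(u)+C_1N^M\|u\|^2\geq\|u\|^2$, with norms in $L^2(B_R)$. Moreover $\mu_N(\R)=\|g\|^2\lesssim1$, and
\begin{align}
8\pi N\fa_N(z)&=\int\frac{d\mu_N(\lambda)}{z-\lambda}+O_z(NR),\label{E:Rmatrix}\\
\Big|\int Wu-N^{-1/2}\langle g,u\rangle\Big|&\lesssim R^{1/2}\min\big\{\fq_+(u)^{1/2},\|u/\jy\|\big\},\label{E:Wu}\\
\|\jy\nabla u\|&\prec\|u\|\qquad\text{for }u\in\Ran P.\label{E:Cacc}
\end{align}
\end{lemma}

\begin{proof}
Let $u$ be radial and $w=u-U$ on $B_R$. Since $w=0$ on $B_r$, we have $\fq(U,w)=0$ and
\[
\fq(w)\geq2R^{-2}\|w\|^2+8\pi R|w(R)|^2 .
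\]
Also $|\xi|^2\leq\|U\|^2\leq2\|u\|^2+R^2\fq(w)$. Applying (W2) to $\theta_1U$ and using \eqref{E:IMS}, we get $\fq(U)\geq-CN^M\|U\|^2$. Hence, for a suitable $C_1$, $\fq_+(u)\geq\|u\|^2+\frac12\fq(w)$. As $u(R)=\xi c/R+w(R)$, (W3) gives
\[
|q(u)|^2\lesssim|\xi|^2+NR\,\fq(w)\lesssim\|u\|^2+NR\,\fq_+(u).
\]
On $\Ran P$ this reads $|q(u)|\lesssim\|u\|$, that is, $\|g\|\lesssim1$. On $\Ran(1-P)$ it reads $|q(u)|^2\lesssim NR\,\fq(u)$. Therefore
\begin{equation}\label{E:high}
\sum_{\lambda_j>(NR)^{-1}}\frac{g_j^2}{\lambda_j}\lesssim NR,\qquad |q(u)-\langle g,u\rangle|^2\lesssim NR\,\fq_+(u).
\end{equation}

Let $u$ be the solution that defines $\fa_N(z)$. Since $z$ is not an eigenvalue of $\sL$, we may normalize it by $u'(R)+u(R)/R=1/R$, and then $u(R)=1-\fa_N(z)/R$. Green's formula gives $(z-\lambda_j)\langle e_j,u\rangle=N^{-1/2}g_j$. The functional $q$ is continuous in the form norm, so $q(u)=\sum_jg_j\langle e_j,u\rangle$. This says that
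\[
8\pi N(\fa_N(z)-R)=\sum_j\frac{g_j^2}{z-\lambda_j},
\]
and \eqref{E:Rmatrix} follows from \eqref{E:high}.

In \eqref{E:Wu} we may replace $u$ by its spherical mean, which does not increase the right side. We have $\int Wu=\fq(1,u)+N^{-1/2}q(u)$ and $\fq_+(1)\lesssim R$. Cauchy-Schwarz for $\fq_+$ and \eqref{E:high} give the first bound. The second follows from \eqref{E:yW} and $\|g\|\lesssim1$.

Finally, let $u\in\Ran P$. Since $\jy^2|W|\lesssim N^M$,
\[
2\|\jy\nabla u\|^2-4\|\jy\nabla u\|\|u\|-CN^M\|u\|^2\leq\re\fq(\jy^2u,u)=\re\langle\jy^2u,\sL u\rangle\lesssim\|u\|^2 ,
\]
which proves \eqref{E:Cacc}.
\end{proof}

The next lemma estimates the energy of a pair that has only the ball $B_\rho$ at its disposal.

\begin{lemma}\label{L:Dyson}
Let $Lr\leq\rho\leq1$, with $L$ large depending on $M$. For $u\in H^1(B_\rho)$ set $w=u-\theta_\rho U$ and $\cE_\rho(u)=\fq_+(U)+Q_\rho(w)\geq0$. Then, with constants independent of $L$,
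\begin{gather}
Q_\rho(u)\geq\tfrac12\cE_\rho(u)-C\big(N^M+\epsilon(\rho)\rho^{-2}\big)\|u\|_{L^2(B_\rho)}^2,\label{E:D1}\\
\int_{R/20<|y|<\rho}\Big(|\partial_{|y|}u|^2+\frac{\one(|y|\leq R)}{R^2}|u|^2\Big)\lesssim\cE_\rho(u)+R^{-1}\|u\|_{L^2(B_{2r})}^2,\label{E:D2}\\
\fq_+(\theta_\rho U)+\|w/\jy\|_{L^2(B_\rho\cap B_R)}^2\lesssim\cE_\rho(u)+\one(\rho<2R)\rho^{-2}\|u\|_{L^2(B_{2r})}^2.\label{E:D3}
\end{gather}
\end{lemma}

\begin{proof}
The function $w$ vanishes in the core, so by (W1) $Q_\rho(w)$ controls $\partial_{|y|}w$ on $B_\rho$ and $w/\jy$ on $B_\rho\cap B_R$. On $r<|y|<2r$ we have $\xi G=u-w$. Hence
\begin{equation}\label{E:xi}
|\xi|^2\lesssim\|u\|_{L^2(B_{2r})}^2+r^2Q_\rho(w).
\end{equation}
Expand $Q_\rho(u)=Q_\rho(\theta_\rho U)+Q_\rho(w)+2\re Q_\rho(\theta_\rho U,w)$. By \eqref{E:IMS} and Lemma \ref{L:G},
\[
Q_\rho(\theta_\rho U)\geq\fq(U)\geq\fq_+(U)-CN^M\big(\|u\|_{L^2(B_r)}^2+|\xi|^2\big).
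\]
The cross term is $\overline\xi\int_{|y|>r}\fh(\theta_\rho G)\,w$. Here $\fh(\theta_\rho G)$ is supported in $\rho/2\leq|y|\leq\rho$ and is $O(\rho^{-2}G)$. So the cross term is at most $C\epsilon(\rho)\rho^{-2}(|\xi|^2+\|u\|_{L^2(B_\rho)}^2)$ in absolute value. Insert \eqref{E:xi}. Since $(N^M+\rho^{-2})r^2$ is small for large $L$, the multiples of $Q_\rho(w)$ are absorbed, and \eqref{E:D1} follows.

For \eqref{E:D2}, write $u=w+\xi\theta_\rho G$ and use the last bound of Lemma \ref{L:G} and \eqref{E:xi}. For \eqref{E:D3}, use the first identity in \eqref{E:IMS}, whose last term vanishes when $\rho\geq2R$, and \eqref{E:xi}.
\end{proof}

\subsection{Stability of Matter}\label{S:stab}

Let $\Psi$ belong to the form domain of $H$ on $L^2(\R^{3n})$. No symmetry is needed. Write $\ex[f]=\int f|\Psi|^2$. For a pair $(i,j)$ we use the coordinates $X=(x_i+x_j)/2$, $y=y_{ij}$, and the list $Z$ of the other positions. Put
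\[
d_{ij}=\dist(X,Z),\qquad\rho_{ij}=\min\{d_{ij}/2,R^{1/2}\}.
\]
These do not depend on $y$. We call the pair \emph{matched} if $\rho_{ij}\geq Lr$ and $|y_{ij}|<\rho_{ij}$, and denote this set of configurations by $\Omega_{ij}$.

Matched pairs are disjoint. Indeed, if $(i,j)$ and $(i,k)$ were both matched, then $|y_{ij}|<\frac12|y_{ik}|+\frac14|y_{ij}|$, and the same would hold with $j$ and $k$ exchanged. Adding these gives a contradiction. A particle in no matched pair is called \emph{single}.

Let $W^\sharp(y)=2\max\{|y|,r\}^{-2}\one(|y|\leq R)$. Outside the core $W\geq W^\sharp$. If an unmatched pair has $|y_{ij}|<r$, then $d_{ij}<2Lr$, so $\varrho_{ijk}\leq3Lr$ for some $k$. By (W1), therefore,
\begin{equation}\label{E:unm}
\sum_{\text{unmatched}}W(y_{ij})+\tfrac12V_3\geq\sum_{\text{unmatched}}W^\sharp(y_{ij}).
\end{equation}
With $\nabla_y^\perp$ the angular part of the gradient, define the nonnegative form
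\begin{align*}
\cP(\Psi)={}&\int\sum_{i\text{ single}}|\nabla_{x_i}\Psi|^2
+\sum_{i<j}\int_{\Omega_{ij}}\Big(\tfrac12|\nabla_X\Psi|^2+2|\nabla_y^\perp\Psi|^2\Big)\\
&+\ex\Big[\sum_{\text{unmatched}}W^\sharp(y_{ij})+\tfrac12V_3\Big]
+\frac12\sum_{i<j}\int_{\rho_{ij}\geq Lr}\cE_{\rho_{ij}}\big(\Psi(X,\cdot,Z)\big)\,dX\,dZ .
\end{align*}

\begin{proposition}[Stability of Matter]\label{P:stab}
If $L$ is large, depending on $M$, then $\langle\Psi,\cK\Psi\rangle\geq\frac{49}{50}\cP(\Psi)$.
\end{proposition}

The proof needs two inequalities of Hardy type, which say that a third particle is rarely close to a pair.

\begin{lemma}\label{L:Hardy}
For every pair $(i,j)$,
\begin{align}
\ex\big[\one(|y_{ij}|\leq R)\,(\langle y_{ij}\rangle+d_{ij})^{-2}\big]&\prec\cP(\Psi),\label{E:H1}\\
\ex\big[\one_{\Omega_{ij}}\,d_{ij}^{-2}\big]&\prec\cP(\Psi)+R^{-1}\|\Psi\|^2.\label{E:H2}
\end{align}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{P:stab} assuming Lemma \ref{L:Hardy}]
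Drop the trap. On $\Omega_{ij}$ write $|\nabla_{x_i}\Psi|^2+|\nabla_{x_j}\Psi|^2=2|\nabla_y\Psi|^2+\frac12|\nabla_X\Psi|^2$, and apply \eqref{E:D1} for fixed $(X,Z)$. Since matched pairs are disjoint, this and \eqref{E:unm} give
\[
\langle\Psi,\widetilde H\Psi\rangle\geq\cP(\Psi)-C\sum_{i<j}\ex\big[\one_{\Omega_{ij}}\big(N^M+\epsilon(\rho_{ij})\rho_{ij}^{-2}\big)\big].
\]
Suppose that $(i,j)$ is matched and $\rho_{ij}\leq R/4$. Let $x_k$ be the point of $Z$ closest to $X$. Then $(i,k)$ is unmatched and $|y_{ik}|\leq\frac52\rho_{ij}\leq R$, so $\rho_{ij}^{-2}\lesssim W^\sharp(y_{ik})$. Each unmatched pair arises in this way at most twice. Also $\epsilon(\rho_{ij})\leq L^{-1/10}+R^{1/2}$. For large $L$, these configurations thus cost at most $\cP(\Psi)/100$.

If $\rho_{ij}>R/4$, then $\epsilon(\rho_{ij})\lesssim R^{1/4}$ and $\rho_{ij}^{-2}\lesssim R^{-1}+d_{ij}^{-2}$. By \eqref{E:H2}, the remaining cost is $\prec R^{1/4}\cP(\Psi)+R^{-3/4}\|\Psi\|^2$. This is at most $\cP(\Psi)/100+R^{-4/5}\|\Psi\|^2$.
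\end{proof}

\begin{proof}[Proof of Lemma \ref{L:Hardy}]
Write $d=d_{ij}$. Let $\vartheta$ be a Lipschitz function with values in $[0,1]$, equal to $0$ on $[0,\frac14]$ and to $1$ on $[\frac12,\infty)$. We prove \eqref{E:H1} separately in three regions.

\emph{Region I: $|y|\leq R/10$ and $d\leq R/2$.} Let $x_k$ be closest to $X$. Both $|y_{ij}|$ and $|y_{ik}|$ are at most $\min\{R,|y|+d\}$, and one of these two pairs is unmatched. For that pair $W^\sharp\geq2(\jy+d)^{-2}$.

\emph{Region II: $|y|\leq R/10$ and $d>R/2$.} Use $d^{-2}\leq\sum_k|X-x_k|^{-2}$ and apply Hardy's inequality in $X$ to $\vartheta(d/R)\Psi$. On the support of $\vartheta(d/R)$ the pair is matched, so $\nabla_X\Psi$ is controlled by $\cP$. The derivative of the cutoff is $O(R^{-1})$ and is supported in Region I.

\emph{Region III: $R/10<|y|\leq R$.} If the pair is unmatched, use $W^\sharp\geq2R^{-2}$. For the matched part, let $u=\Psi(X,\cdot,Z)$. By \eqref{E:D2},
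\[
(R+d)^{-2}\int_{R/10<|y|<\min\{\rho_{ij},R\}}|u|^2\lesssim\cE_{\rho_{ij}}(u)+(R+d)^{-2}\|u\|_{L^2(B_{2r})}^2 .
\]
The last term is covered by Regions I and II. This proves \eqref{E:H1}.

In \eqref{E:H2}, the part $|y|\leq R/10$ follows from \eqref{E:H1}, because $\jy\lesssim d$ on $\Omega_{ij}$. On the rest of $\Omega_{ij}$ we have $\delta:=\min_{l\neq i}|y_{il}|>R/10$ and $d^{-2}\lesssim\sum_{k\neq i}|y_{ik}|^{-2}$. Apply Hardy's inequality in $x_i$ to $\vartheta(5\delta/R)\Psi$. It remains to bound
\[
\int_{\delta\geq R/20}|\nabla_{x_i}\Psi|^2+R^{-2}\,\ex\big[\one(R/20\leq\delta\leq R/10)\big].
\]
In the first term, the configurations where $i$ is single appear in $\cP$. Where $(i,l)$ is matched, we have $|y_{il}|\geq R/20$. There we split $\nabla_{x_i}=\frac12\nabla_X+\nabla_y$ in the coordinates of $(i,l)$, and use \eqref{E:D2} for the radial derivative and $\cP$ for the others. In the second term, let $x_l$ be the nearest neighbor of $x_i$. Use $W^\sharp(y_{il})$ if $(i,l)$ is unmatched and \eqref{E:D2} if it is matched. The total is $\prec\cP(\Psi)+R^{-1}\|\Psi\|^2$.
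\end{proof}

\subsection{Removing the Three-body Repulsion}\label{S:shield}

\begin{proof}[Proof of Theorem \ref{T:energy}]
Proposition \ref{P:stab} gives $\cK\geq0$. Fix a triple, write $\varrho=\varrho_{ijk}$, and let
\[
\hat\varrho=\min\{\max\{\varrho,3Lr\},R/2\},\qquad I=\one(\varrho<R/2).
\]
If $3Lr<\varrho<R/2$, all three distances in the triple are below $R$, and at least two of the three pairs are unmatched. The squares of their lengths sum to at most $2\varrho^2$. So their $W^\sharp$ sum to at least $4/(\varrho^2+r^2)\geq3.9\,\varrho^{-2}$, if $L$ is large. If $\varrho\leq3Lr$, then $\frac12V_3\geq4\hat\varrho^{-2}$. By Proposition \ref{P:stab},
\[
\cK\geq3.8\,I\hat\varrho^{-2}.
\]
The weight $\varpi=(R/(2\hat\varrho))^{3/2}$ is bounded and Lipschitz. Since $|\nabla\varrho|^2=3/2$, we have $|\nabla\varpi|^2\leq\frac{27}8I\hat\varrho^{-2}\varpi^2$, and $\frac{27}8<3.4$.

Let $\beta<\infty$ be the norm of $\varpi$ as an operator from $\cS$ to $L^2$. If $\Psi\in\cS$, then $\cK\Psi\in\cS$ and $\|\cK\Psi\|\leq E\|\Psi\|$. Hence
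\[
0.4\,\|I\hat\varrho^{-1}\varpi\Psi\|^2\leq\langle\varpi\Psi,\cK\varpi\Psi\rangle-\big\||\nabla\varpi|\Psi\big\|^2=\re\langle\varpi\Psi,\varpi\cK\Psi\rangle\leq\beta^2E\|\Psi\|^2 .
\]
Since $\varpi=1$ where $I=0$, this gives $\beta^2\leq1+R^2E\beta^2$, so $\beta^2\leq2$. Restricting the left side to $\varrho\leq3Lr$, we find
\[
\|\one(\varrho\leq3Lr)\Psi\|\lesssim r\,(r/R)^{3/2}E^{1/2}\|\Psi\| .
\]
Sum over the triples and use $r\leq R^4$ to get
\[
\|V_3\Psi\|\prec r^{1/2}R^{-3/2}E^{1/2}\|\Psi\|\leq R^{1/20}\|\Psi\|.
\]
The second bound in \eqref{E:shield} is Duhamel's formula, because $e^{-it\widetilde H}$ preserves $\cS$.
\end{proof}

\subsection{The Atom-molecule Coupling}\label{S:coupling}

From now on we work in the bosonic Fock space, with annihilation operators $a(x)$ and number operator $\cN$. The objects $H$, $V_3$ and $\cS$ are defined sector by sector, and all vectors have between $3$ and $2N$ particles. Put
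\[
\Psi_2(X,y)=a(X+y/2)\,a(X-y/2)\Psi .
\]
This is also a function of the positions $Z$ of the remaining particles, and we write $d=\dist(X,Z)$. Norms of such vector valued functions are $L^2$ norms in all variables.

\begin{proposition}\label{P:coupling}
Let $\Psi\in\cS$ with $\|\Psi\|\leq1$, and let $\cV(x)=\int W(x-x')\,a(x')a(x)\Psi\,dx'$. Then
\begin{align}
\big\|\one(|y|\leq R)(\jy+d)^{-1}\Psi_2\big\|&\prec E^{1/2},\label{E:triple}\\
\big\|\cV(X)-N^{-1/2}\langle g,\Psi_2(X,\cdot)\rangle_{L^2(B_R)}\big\|&\prec R^{1/20}.\label{E:V}
\end{align}
\end{proposition}

\begin{proof}
Proposition \ref{P:stab} gives $\cP(\Psi)\lesssim E$, so \eqref{E:triple} is \eqref{E:H1}.

We have $\cV(X)=\int W(y)\Psi_2(X+y/2,y)\,dy$, and we first remove the shift by $y/2$. Let $|y|\leq R$. If $d\geq3L\jy$, the pair stays matched as its center moves from $X$ to $X+y/2$. Then the increment of $\Psi_2$ is at most $|y|$ times a mean of $|\nabla_X\Psi_2|$ over matched configurations. If $d<3L\jy$, then $\dist(\cdot,Z)\lesssim\jy$ at both endpoints, and \eqref{E:triple} applies to each. Thus
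\[
\big\|\one(|y|\leq R)\jy^{-1}\big(\Psi_2(X+y/2,y)-\Psi_2(X,y)\big)\big\|\prec E^{1/2}.
\]
By \eqref{E:yW}, removing the shift costs $\prec(RE)^{1/2}=R^{1/20}$.

Now fix $(X,Z)$, and let $u=\Psi_2(X,\cdot,Z)$ and $\rho=\min\{d/2,R^{1/2}\}$. On $B_R$ write $u=u_1+u_2$, where $u_1=\theta_\rho U$ if $\rho\geq Lr$ and $u_1=0$ otherwise. Then $u_2$ equals $w$ where the pair is matched and $u$ where it is not. By \eqref{E:D3}, \eqref{E:triple} and the $W^\sharp$ term of $\cP$,
\[
\int\big(\fq_+(u_1)+\|u_2/\jy\|_{L^2(B_R)}^2\big)\,dX\,dZ\prec E .
\]
Applying \eqref{E:Wu} to $u_1$ and to $u_2$ proves \eqref{E:V}.
\end{proof}

\section{Derivation of the 3D Non-Markovian NLS}\label{S:derivation}

\subsection{Proof of Theorem \ref{T:main}}

We need a lemma on the limit equation and a proposition that compares it with the many-body evolution.

\begin{lemma}[Well-posedness]\label{L:PDE}
Let $\mu(\R)\leq C_0$, $\phi_0\in\Sigma^1$ and $\|\phi_0\|_{L^2}=1$. Then \eqref{E:system} has a unique global solution with $\phi\in C(\R_+;\Sigma^1)\cap L^{8/3}_{\mathrm{loc}}W^{1,4}$, and its mass is conserved. On $[0,T]$ the following hold, with constants depending on $\mu$ only through $C_0$.

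(i) The map $\phi_0\mapsto(\phi,\zeta)$ is Lipschitz from $L^2$ to $L^\infty_t(L^2\times L^2(\mu;L^2))$.

(ii) $\int_0^T(\|\phi\|_{L^\infty}+\|\chi\|_{L^\infty})\,dt$ is bounded in terms of $\|\phi_0\|_{\Sigma^1}$.

(iii) If $\phi_0\in\bigcap_k\Sigma^k$, then $\phi$, $\chi$, $\partial_t\phi$ and $\partial_t\chi$ are bounded in every $\Sigma^k$, and $\zeta$ is bounded in every $L^2(\mu;\Sigma^k)$.

\noindent Finally, if $\mu_N(\R)\leq C_0$ and $\mu_N\to\mu$ vaguely, the corresponding solutions satisfy $\phi_N\to\phi$ in $C([0,T];L^2)$.
\end{lemma}

The map $\zeta\mapsto\sum_jg_j\zeta_{\lambda_j}e_j$ is an isometry from $L^2(\mu_N)$ into $\Ran P$. It turns \eqref{E:system} for $\mu_N$ into
\begin{equation}\label{E:systemN}
i\partial_t\phi_N=h\phi_N+\overline{\phi_N}\,\chi_N,\qquad
i\partial_t\zeta_N=(\hm+\sL)\zeta_N+\phi_N^2\,g,\qquad\chi_N=\langle g,\zeta_N\rangle,
\end{equation}
with $\zeta_N(0)=0$. We regard $\zeta_N(t)$ as a function of $(X,y)$ that vanishes for $|y|>R$. Define the fields of isolated atoms and of pairs by
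\[
\ba\Psi(x)=N^{-1/2}\one(\dist(x,Z)>R)\,a(x)\Psi,\qquad
\bb\Psi(X,y)=N^{-1/2}\one(|y|\leq R)\,\Psi_2(X,y),
\]
and let $\ba'=N^{-1/2}a-\ba$. For fixed $Z$, the function $\ba'\Psi$ is supported in a set of measure $O(NR^3)$. So, by Cauchy-Schwarz,
\begin{equation}\label{E:aprime}
\Big\|\int|\ba'\Psi(x)|\,dx\Big\|\lesssim(NR^3)^{1/2}\|\Psi\| .
\end{equation}

\begin{proposition}[Convergence]\label{P:Gronwall}
Let $(\phi_N,\zeta_N)$ solve \eqref{E:systemN} with a normalized datum $\phi_0\in\bigcap_k\Sigma^k$. Let $\Psi(t)=e^{-it\widetilde H}\Psi(0)$, where $\Psi(0)\in\cS$ is normalized. Then
\[
\limsup_{N\to\infty}\sup_{t\leq T}\Big(\|(\ba-\phi_N)\Psi\|^2+\|(\bb-\zeta_N)\Psi\|^2\Big)
\leq C\limsup_{N\to\infty}\big\|(N^{-1/2}a-\phi_0)\Psi(0)\big\|^2,
\]
where $C$ depends only on $M$, $\omega$, $T$ and an upper bound for $\|\phi_0\|_{\Sigma^1}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{T:main} assuming Lemma \ref{L:PDE} and Proposition \ref{P:Gronwall}]
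By Lemma \ref{L:Robin}, the measures $\mu_N$ have bounded mass and their Stieltjes transforms converge. Hence they converge vaguely to a finite measure $\mu$, and \eqref{E:T} holds. Let $(\phi_N,\zeta_N)$ solve \eqref{E:systemN} with datum $\phi_0$. By Lemma \ref{L:PDE}, $\phi_N(t)\to\phi(t)$ in $L^2$, and $\|\zeta_N(t)\|^2\to1-\|\phi(t)\|^2$.

Proposition \ref{P:Gronwall} concerns states with a definite phase, so we superpose neighboring particle numbers. Fix a large integer $J$. Let $\Phi_0=\psi_N(0)$ and, for $1\leq j\leq J$,
\[
\Phi_j=\big(N^{-1/2}a^*(\phi_0)\big)^j\Phi_0,\qquad\Phi_{-j}=\big(N^{-1/2}a(\phi_0)\big)^j\Phi_0 .
\]
The operators $N^{-1/2}a(\phi_0)$ and $N^{-1/2}a^*(\phi_0)$ are uniformly bounded on these sectors and commute with $\cN_\perp=\cN-a^*(\phi_0)a(\phi_0)$. By (b), $\langle\Phi_j,\cN_\perp\Phi_j\rangle=o(N)$. It follows that
\begin{equation}\label{E:ladder}
\|\Phi_j\|\to1,\qquad\|N^{-1/2}a(x)\Phi_j-\phi_0(x)\Phi_{j-1}\|\to0 .
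\end{equation}
By (c) and $\phi_0\in\Sigma^1$, the expectation of $\sum_ih_{x_i}$ in $\Phi_j$ is $\prec1$. Since $\sum|W(y_{il})|+V_3\prec\sum|y_{il}|^{-2}$, Hardy's inequality gives $\langle\Phi_j,\cK\Phi_j\rangle\lesssim R^{-4/5}$. So the projection $\Phi_j'$ of $\Phi_j$ onto $\cS$ satisfies $\|\Phi_j'-\Phi_j\|\lesssim R^{1/20}$. Put $\Phi_j'(t)=e^{-it\widetilde H}\Phi_j'$. By \eqref{E:shield},
\begin{equation}\label{E:true}
\|\psi_N(t)-\Phi_0'(t)\|\prec(1+t)R^{1/20}.
\end{equation}

Let $p_j=J^{-1/2}\cos(\pi j/2J)$ for $|j|\leq J$. Then $\sum p_j^2=1$ and $\sum(p_j-p_{j-1})^2\lesssim J^{-2}$. Let $\Psi(0)$ be the normalization of $\sum p_j\Phi_j'$. Choose a normalized $\phi_0^J\in\bigcap_k\Sigma^k$ with $\|\phi_0^J-\phi_0\|_{\Sigma^1}\leq1/J$. By \eqref{E:ladder},
\[
\limsup_{N\to\infty}\|(N^{-1/2}a-\phi_0^J)\Psi(0)\|^2\lesssim J^{-2}.
\]
Apply Proposition \ref{P:Gronwall} with datum $\phi_0^J$, and use Lemma \ref{L:PDE}(i) to return to the datum $\phi_0$. We obtain
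\[
\limsup_{N\to\infty}\Big(\|(\ba-\phi_N(t))\Psi(t)\|^2+\|(\bb-\zeta_N(t))\Psi(t)\|^2\Big)\leq CJ^{-2}.
\]
Now project onto single sectors. For fixed $j$ we have $p_j=J^{-1/2}(1+O(J^{-2}))$, so dividing by $p_j^2$ gives
\[
\limsup_{N\to\infty}\Big(\|\ba\Phi_j'(t)-\phi(t)\Phi_{j-1}'(t)\|^2+\|\bb\Phi_0'(t)-\zeta_N(t)\Phi_{-2}'(t)\|^2\Big)\leq CJ^{-1}.
\]
The vectors here do not depend on $J$, so the left side is zero.

Let $f_1,\dots,f_k\in C_c^\infty(\R^3)$. Iterating the first limit and using \eqref{E:aprime} and \eqref{E:true}, we get
\[
\Big\|N^{-k/2}a(f_1)\cdots a(f_k)\psi_N(t)-\prod_{i=1}^k\langle f_i,\phi(t)\rangle\,\Phi_{-k}'(t)\Big\|\to0 .
\]
Thus the matrix elements of $\gamma_N^{(k)}(t)$ between such tensor products converge to those of $|\phi(t)\rangle\langle\phi(t)|^{\otimes k}$. By density, \eqref{E:atoms} follows.

The map $\bb$ has norm $O(N^{1/2})$, so \eqref{E:true} and the second limit give $\|\bb\psi_N(t)-\zeta_N(t)\Phi_{-2}'(t)\|\to0$. The partial trace of $|\bb\psi_N\rangle\langle\bb\psi_N|$ over the Fock space is $(N-1)\Pi\gamma_N^{(2)}\Pi$. This proves \eqref{E:molecules}.
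\end{proof}

\begin{proof}[Proof of Convergence]
We drop the index $N$ from $\phi$, $\zeta$ and $\chi$. Fix $\ell\in(0,1)$. Terms $O(\ell^{1/2})$ below are uniform in $N$ and $t\leq T$, with constants depending on the bounds of Lemma \ref{L:PDE}(iii). Terms $o(1)$ tend to zero as $N\to\infty$ for fixed $\ell$, uniformly in $t\leq T$. In particular, anything $\prec R^{1/20}$ is $o(1)$.

\emph{Step 1: the counting functional.} We extend the molecular wave function beyond the barrier by
\[
F=\zeta+F_{\mathrm{out}},\qquad F_{\mathrm{out}}(X,y)=-\frac{\chi(X)\,\theta_\ell(y)}{8\pi N^{1/2}|y|}\,\one(|y|>R).
\]
Since $q(\zeta)=\chi$ and $\zeta$ satisfies the Robin condition, $F$ and its normal derivative are continuous across $|y|=R$. Let $\delta_\ell=(4\pi)^{-1}\Delta(\theta_\ell/|y|)$ for $y\neq0$. This is a smooth radial function of the form $\ell^{-3}\delta_1(y/\ell)$, with integral one. By \eqref{E:systemN},
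\begin{equation}\label{E:Feq}
\big(\hm+\fh+\tfrac12\omega^2|y|^2-i\partial_t\big)F=-\phi^2g+N^{-1/2}\chi\,\delta_\ell+F_{\mathrm{err}},
\end{equation}
where $F_{\mathrm{err}}=(\hm-i\partial_t)F_{\mathrm{out}}+\frac12\omega^2|y|^2F$. By Lemma \ref{L:PDE}(iii),
\begin{equation}\label{E:Fout}
N^{1/2}\Big(\|F_{\mathrm{out}}\|+\|F_{\mathrm{err}}\|+\big\|\sup_X|F_{\mathrm{out}}|\big\|_{L^2_y}\Big)=O(\ell^{1/2})+o(1).
\end{equation}
We also regard $F$ as a symmetric function $F[x,x']$ of two positions, and let $B(F)=\iint\overline{F[x,x']}\,a(x)a(x')$. On our sectors $B(F)$ has norm $O(N\|F\|)$. Define
\[
\alpha=N^{-1}\langle\Psi,\cN\Psi\rangle+1-2\re\mathcal A,\qquad\mathcal A=N^{-1/2}\big\langle\Psi,(a(\phi)+B(F))\Psi\big\rangle .
\]
Then $\alpha(0)=\|(N^{-1/2}a-\phi_0)\Psi(0)\|^2$. Put
\[
\eta_1=(\ba-\phi)\Psi,\qquad\eta_2=(\bb-\zeta)\Psi,\qquad D=\|\eta_1\|^2+\|\eta_2\|^2 .
\]
A particle with at most one neighbor within distance $R$ is counted exactly once in $N\|\ba\Psi\|^2+N\|\bb\Psi\|^2$. The other particles contribute at most $\|\one(|y|\leq R,\,d\leq2R)\Psi_2\|^2\prec R^2E$, by \eqref{E:triple}. Hence
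\[
\|\ba\Psi\|^2+\|\bb\Psi\|^2\leq N^{-1}\langle\Psi,\cN\Psi\rangle+o(1).
\]
Expanding $D$ and using $\|\phi\|^2+\|\zeta\|^2=1$, \eqref{E:aprime} and \eqref{E:Fout}, we get
\begin{equation}\label{E:coercive}
D\leq\alpha+O(\ell^{1/2})+o(1).
\end{equation}

\emph{Step 2: the time derivative.} By \eqref{E:shield}, the commutator with $V_3$ contributes $o(1)$ to $\dot{\mathcal A}$. The commutation relations, \eqref{E:systemN}, \eqref{E:Feq} and \eqref{E:Fout} give
\begin{equation}\label{E:Adot}
i\dot{\mathcal A}=-\int\phi\overline\chi\,\langle\Psi,\ba\Psi\rangle-\int\overline\phi^{\,2}\langle\Psi,\bb_g\Psi\rangle+I_1+I_2+2I_3+O(\ell^{1/2})+o(1),
\end{equation}
where $\bb_g\Psi(X)=\langle g,\bb\Psi(X,\cdot)\rangle$ and
\begin{align*}
I_1&=N^{-1/2}\iint\overline{\phi(x)}\,W(x-z)\,\langle a(z)\Psi,a(x)a(z)\Psi\rangle,\\
I_2&=N^{-1}\iint\overline{\Gamma(x,x')}\,\langle\Psi,a(x)a(x')\Psi\rangle,\qquad\Gamma(x,x')=\chi\big(\tfrac{x+x'}2\big)\delta_\ell(x-x'),\\
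I_3&=N^{-1/2}\iiint\overline{F[x,x']}\,W(x-z)\,\langle a(z)\Psi,a(x')a(x)a(z)\Psi\rangle .
\end{align*}
We will use that, by \eqref{E:V} and \eqref{E:triple},
\begin{equation}\label{E:bg}
\|\cV-\bb_g\Psi\|+\|\one(d\leq R)\,\bb_g\Psi\|\prec R^{1/20}.
\end{equation}

\emph{Step 3: the term $I_1$.} Replacing $\phi(x)$ by $\phi(z)$ costs at most $N^C\|\nabla\phi\|_{L^\infty}\|\jy W\|_{L^2}=o(1)$. The $x$ integral then produces $\cV(z)$. Since $\ba'\Psi$ is supported in $\{d\leq R\}$, \eqref{E:bg} gives
\begin{equation}\label{E:I1}
I_1=\int\overline\phi\,\langle\ba\Psi,\bb_g\Psi\rangle+o(1).
\end{equation}

\emph{Step 4: the term $I_2$.} Let $\tilde a(x)=N^{-1/2}a(x)-\phi(x)$, so that $\tilde a\Psi=\eta_1+\ba'\Psi$. Since $\int\overline{\Gamma(x,x')}\phi(x')\,dx'=\overline\chi\phi(x)+O(\ell)$ in $L^2$, we have
\[
I_2=\int\overline\chi\phi^2+2\int\overline\chi\phi\,\langle\Psi,\eta_1\rangle+I_2'+O(\ell)+o(1),\qquad
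I_2'=\iint\overline\Gamma\,\langle\Psi,\tilde a(x)\tilde a(x')\Psi\rangle .
\]
The kernel $\Gamma$ is symmetric and Hilbert-Schmidt. So $\Gamma=\sum_js_jf_j\otimes f_j$ with orthonormal $f_j$, and $0\leq s_j\leq C\|\chi\|_{L^\infty}$ by Schur's test. As $\|\tilde a(f_j)^*\Psi\|\leq\|\tilde a(f_j)\Psi\|+N^{-1/2}$,
\[
|I_2'|\leq\sum_js_j\|\tilde a(f_j)\Psi\|^2+N^{-1/2}\|\Gamma\|_{L^2}\|\tilde a\Psi\| .
\]
The last term is $o(1)$. In the sum, $\eta_1$ contributes at most $C\|\chi\|_{L^\infty}\|\eta_1\|^2$. By Cauchy-Schwarz, $\ba'\Psi$ contributes at most $2\|\ba'\Psi\|\,\|\Gamma^*\ba'\Psi\|$. This is $o(1)$ by \eqref{E:aprime}, because $\Gamma^*$ maps $L^1$ to $L^2$ with norm $O(\ell^{-3/2})$. Hence
\begin{equation}\label{E:I2}
|I_2'|\leq C\|\chi\|_{L^\infty}D+o(1).
\end{equation}

\emph{Step 5: the term $I_3$.} We claim that
\begin{equation}\label{E:I3}
I_3=O(\ell^{1/2})+o(1).
\end{equation}
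Let $\mathfrak F(v)=\sup_X\big(|F|+|\nabla_XF|+\langle v\rangle|\nabla_vF|\big)(X,v)$. Sobolev's inequality in $X$, Lemma \ref{L:PDE}(iii) and \eqref{E:Cacc} give $\|\mathfrak F\|_{L^2}\prec1$.

We first replace $F[x,x']$ by $F[z,x']$. Write $x=z+y$ and $x'=z-v$, with $|y|\leq R$. The difference is $F(X+y/2,v+y)-F(X,v)$, where $X=(z+x')/2$, and
\[
\Big\|(\jy+|v|)\sup_X\big|F(X+y/2,v+y)-F(X,v)\big|\Big\|_{L^2_v}\lesssim\jy\,\|\mathfrak F\|_{L^2}.
\]
Indeed, for $|v|\leq2\jy$ we bound the two values separately. For $|v|>2\jy$ we integrate the gradient along the segment, on which $\langle v+\tau y\rangle\gtrsim\jy+|v|$, and use that $F(X,\cdot)$ is supported in $B_1$. By Cauchy-Schwarz, the error of the replacement is therefore at most a constant times
\[
\|\mathfrak F\|_{L^2}\|\jy W\|_{L^2}\Big(\int_{|y|\leq R}\frac{\|a(z-v)a(z+y)a(z)\Psi\|^2}{(\jy+|v|)^2}\,dv\,dy\,dz\Big)^{1/2}.
\]
The particle at $z-v$ is a third particle for the pair $(z+y,z)$, so $d\leq\jy+|v|$. By \eqref{E:triple} and \eqref{E:yW}, the error is $\prec(RE)^{1/2}$.

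After the replacement, the $x$ integral produces $\cV(z)$. By \eqref{E:bg},
\[
I_3=N^{-1/2}\iint\overline{F[z,x']}\,\langle a(z)\Psi,a(x')\,\bb_g\Psi(z)\rangle\,dz\,dx'+o(1).
\]
The part $|z-x'|\leq R$ involves $\bb_g\Psi$ only on $\{d\leq R\}$, so it is $o(1)$ by \eqref{E:bg}. The remaining part is at most
\[
CN^{1/2}\big\|\sup_X|F_{\mathrm{out}}|\big\|_{L^2_y}\|\bb_g\Psi\|=O(\ell^{1/2})+o(1).
\]
This proves \eqref{E:I3}.

\emph{Step 6: cancellation.} Insert Steps 3--5 into \eqref{E:Adot}, and write $\ba\Psi=\phi\Psi+\eta_1$ and $\bb_g\Psi=\chi\Psi+\langle g,\eta_2\rangle$. The terms without $\eta_1$ and $\eta_2$ cancel, and so do those linear in $\eta_2$. What remains is
\[
i\dot{\mathcal A}=2\re\int\overline\chi\phi\,\langle\Psi,\eta_1\rangle+\int\overline\phi\,\big\langle\eta_1,\langle g,\eta_2\rangle\big\rangle+I_2'+O(\ell^{1/2})+o(1).
\]
The first term is real, and $\dot\alpha=-2\im(i\dot{\mathcal A})$. Hence
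\[
|\dot\alpha|\leq C\big(\|\phi\|_{L^\infty}+\|\chi\|_{L^\infty}\big)D+O(\ell^{1/2})+o(1),
\]
with $C$ depending only on $M$. Combine this with \eqref{E:coercive}, Lemma \ref{L:PDE}(ii) and Gronwall's inequality. Letting $N\to\infty$ and then $\ell\to0$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Well-posedness]
This is the mass-subcritical theory, carried out for one molecular field in \cite{HOT}. For an interval $I=[t_0,t_1]$ of length at most one, let $S=L^\infty_IL^2\cap L^{8/3}_IL^4$. The Strichartz estimates \cite[\S\S2.3, 9.2]{Cazenave} state that
\[
\|u\|_S\leq C\|u(t_0)\|_{L^2}+C\|(i\partial_t-A)u\|_{L^{8/5}_IL^{4/3}+L^1_IL^2}
\]
for $A=h$ and $A=\hm$. They hold for $A=\hm+\lambda$ with the same constant. We measure $\zeta$ in $L^2(\mu;S)$, so that $\|\chi\|_S\leq C_0^{1/2}\|\zeta\|_{L^2(\mu;S)}$. Since
\[
\|uv\|_{L^{8/5}_IL^{4/3}}\leq|I|^{1/4}\|u\|_{L^\infty_IL^2}\|v\|_{L^{8/3}_IL^4},
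\]
the contraction principle applies on intervals whose length depends only on $C_0$, $\omega$ and the mass. The mass is conserved, so the solution is global and (i) holds.

The commutators of $h$ and $\hm$ with $\nabla$ and $\omega x$ are linear in $\nabla$ and $\omega x$. The same estimates therefore bound $(\nabla,\omega x)(\phi,\zeta)$ in the Strichartz norms. Then (ii) follows from $W^{1,4}\subset L^\infty$.

The inequality $\|uv\|_{\Sigma^k}\leq C\|u\|_{L^\infty}\|v\|_{\Sigma^k}+C\|v\|_{L^\infty}\|u\|_{\Sigma^k}$, together with (ii) and Gronwall's inequality, bounds $\phi$, $\zeta$ and $\chi$ in $\Sigma^k$. The equation then bounds $\partial_t\phi$. To bound $\partial_t\chi$, differentiate
\begin{equation}\label{E:chi}
\chi(t)=-i\int_0^tm(\tau)\,e^{-i\tau\hm}\phi^2(t-\tau)\,d\tau
\end{equation}
and use $|m|\leq C_0$. This gives (iii).

If $\mu_N\to\mu$ vaguely, then $m_N\to m$ weak* in $L^\infty(\R)$, because Fourier transforms of integrable functions vanish at infinity. Since $\phi^2\in C([0,T];L^2)$, the quantity
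\[
o_N(t)=\Big\|\int_0^t(m_N-m)(\tau)\,e^{-i\tau\hm}\phi^2(t-\tau)\,d\tau\Big\|_{L^2}
\]
is bounded and tends to zero for each $t$. By \eqref{E:chi},
\[
\|\chi_N(t)-\chi(t)\|_{L^2}\leq o_N(t)+C_0\int_0^t\big(\|\phi_N\|_{L^\infty}+\|\phi\|_{L^\infty}\big)\|\phi_N-\phi\|_{L^2}\,d\tau .
\]
Duhamel's formula, (ii) and Gronwall's inequality now give $\phi_N\to\phi$.
\end{proof}

\subsection{Proof of Theorem \ref{T:class}}

Part (i) follows from \eqref{E:Rmatrix}, the bound $\mu_N(\R)\lesssim1$ and Helly's theorem. We prove (ii).

\emph{The barrier.} Take $R=N^{-K}$ and $W=2|y|^{-2}$ for $r\leq|y|\leq R$. Let $\sigma=(\sqrt5-1)/2$, and define $r$ by
\[
r^{2\sigma-1}=\Theta R^{2\sigma}/N,
\]
with a constant $\Theta\geq1$ to be chosen. Since $2\sigma/(2\sigma-1)>4$, we have $r\leq R^4$ for large $N$. Let $f_0$ solve $(-2\Delta+2|y|^{-2}\one(|y|\leq R))f_0=0$ for $y\neq0$, with $f_0=N^{-1/2}/|y|$ for $|y|\geq R$. In $B_R$ it is a positive combination of $|y|^{-1-\sigma}$ and $|y|^\sigma$, comparable to $N^{-1/2}R^\sigma|y|^{-1-\sigma}$. Hence the integrals of $f_0^2$ over $\{r<|y|<2r\}$ and over $\{r/2<|y|<R\}$ are both comparable to $1/\Theta$. So (W3) holds once $M\geq C\Theta$.

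If $\mu=0$, take $\Theta=1$ and $W=2r^{-2}$ in the core. Then $\sL\geq2R^{-2}$, so $\mu_N=0$ and \eqref{E:Rmatrix} gives \eqref{E:T}.

\emph{The core.} Suppose next that $\mu\neq0$ has $n$ atoms. Then
\[
\int\frac{d\mu(\lambda)}{z-\lambda}=\mu(\R)\big[(z-\mathbb J)^{-1}\big]_{11}
\]
for an $n\times n$ Jacobi matrix $\mathbb J$. We write its entries as $\mathbb J_{j,j+1}=\mathbb J_{j+1,j}=-b_j<0$ and $\mathbb J_{jj}=\nu_j+b_{j-1}+b_j$, with $b_0=b_n=0$. Put $\mathfrak m=(8\pi)^2/\mu(\R)$, and fix $\Theta$ so large that $\int_{r/2<|y|<R}f_0^2<\mathfrak m/2$. Thus $\Theta$ and $M$ depend only on $\mu(\R)$.

We construct a positive radial function $f$ that equals $f_0$ for $s=|y|\geq r$. Call $4\pi s^2f^2\,ds$ the \emph{mass} and $(8\pi s^2f^2)^{-1}ds$ the \emph{resistance}. On $[r/2,r]$, let $\log f$ interpolate between $\log r^{-1}$ and $\log f_0$ by a fixed smooth cutoff at scale $r$, so that $r^{-1}\leq f\leq f_0$ there.

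In $(r/4,r/2)$ choose disjoint intervals $I_1,I_1',I_2,\dots,I_{n-1}',I_n$, listed from the outside in, with lengths proportional to $r$. Set $f=r^{-1}$ elsewhere in $[0,r/2]$. On $I_j$ let $f=r^{-1}e^{A_j\vartheta_j}$, and on $I_j'$ let $f=r^{-1}e^{-A_j'\vartheta_j'}$. Here $\vartheta_j$ and $\vartheta_j'$ are fixed nonnegative smooth bumps at scale $r$.

Call $I_1\cup[r/2,R]$ the first well and $I_j$, $j\geq2$, the other wells. Call the $I_j'$ necks. By continuity we can choose $A_j,A_j'>0$ so that each well has mass $\mathfrak m$ and the $j$-th neck has resistance $(\mathfrak mb_j)^{-1}$. These amplitudes are $O(\log(1/r))$. In $[r/4,R]$, the mass outside the wells is $O(r)$, and the resistance outside the necks is $O(r+NR)$.

Let $V$ be constant on each $I_j$ and zero elsewhere, with $\int_{I_j}V\,4\pi s^2f^2ds=\mathfrak m\nu_j$. It is bounded uniformly in $N$. Define
\[
W=2\Delta f/f+V .
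\]
This agrees with the barrier for $r\leq|y|\leq R$ and vanishes for $|y|>R$. In the core $|W|\leq Cr^{-2}\log^2(1/r)\leq N^Mr^{-2}$ for large $N$. The substitution $u=fv$ shows that $\fh\geq-\|V\|_{L^\infty}$. So $W$ is $(M,K)$-shielded.

\emph{The scattering length.} Write the regular solution of $\fh u=zu$ as $u=fv$ with $v(0)=1$, and let $p=8\pi s^2f^2v'$. Then
\[
v'=\frac{p}{8\pi s^2f^2},\qquad p'=4\pi s^2f^2\,(V-z)\,v .
\]
At $s=r/4$ we have $(v,p)\to(1,0)$. By Gronwall's inequality, the transfer matrix of this system converges as $N\to\infty$, locally uniformly in $z$. In the limit, crossing the $j$-th well adds $\mathfrak m(\nu_j-z)v$ to $p$, crossing the $j$-th neck adds $p/(\mathfrak mb_j)$ to $v$, and nothing else changes.

Let $v_j$ be the limit of $v$ in the $j$-th well, and $p_*$ the limit of $p(R)$. The relations above say that
\[
(\mathbb J-z)(v_1,\dots,v_n)^T=\mathfrak m^{-1}p_*\,(1,0,\dots,0)^T.
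\]
As $v_n=1$ and $z\notin\R$, we have $p_*\neq0$. Since $f'(R)+f(R)/R=0$, the definition of $\fa_N$ gives $R-\fa_N(z)=v(R)/v'(R)=8\pi N^{-1}v(R)/p(R)$. Therefore
\[
8\pi N\fa_N(z)\to-(8\pi)^2\frac{v_1}{p_*}=\mu(\R)\big[(z-\mathbb J)^{-1}\big]_{11},
\]
locally uniformly in the upper half plane. This is \eqref{E:T}.

A general $\mu$ is a weak limit of finitely supported measures $\mu^{(n)}$ with the same total mass, and hence with the same $\Theta$ and $M$. For $N$ particles, use the potential built for $\mu^{(n(N))}$, with $n(N)\to\infty$ slowly enough. This completes the proof of Theorem \ref{T:class}. \qed

\begin{remark}[The cubic NLS as a Markovian limit]
Let $\im b<0$ and $m(t)=\nu e^{i\nu t/b}$ for $t\geq0$. This kernel comes from a Cauchy distribution of total mass $\nu$. As $\nu\to\infty$, $-im$ is an approximate identity with integral $b$ and bounded $L^1(\R_+)$ norm. Since $\Sigma^2$ is an algebra, \eqref{E:chi} and Gronwall's inequality show that, for $\phi_0\in\Sigma^2$, the solution of \eqref{E:NLS} converges to that of
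\[
i\partial_t\phi=h\phi+b|\phi|^2\phi
\]
on compact subintervals of the lifespan of the latter. Letting $\im b\to0$ afterwards, one finds the 3D cubic NLS with any real coupling, focusing or defocusing, in the closure of the family \eqref{E:NLS}. By Lemma \ref{L:PDE}, the equations \eqref{E:NLS} themselves never blow up.
\end{remark}

\begin{thebibliography}{99}
\bibitem{Agmon} S. Agmon, \emph{Lectures on Exponential Decay of Solutions of Second-Order Elliptic Equations}, Princeton University Press, 1982.
\bibitem{BOS} N. Benedikter, G. de Oliveira, and B. Schlein, \emph{Quantitative derivation of the Gross-Pitaevskii equation}, Comm. Pure Appl. Math. \textbf{68} (2015).
\bibitem{BDN} L. Bo{\ss}mann, C. Dietze, and P. T. Nam, \emph{Focusing dynamics of 2D Bose gases in the instability regime}, arXiv:2307.00956.
\bibitem{CCFT} R. Carlone, M. Correggi, D. Finco, and A. Teta, \emph{A quantum model of Feshbach resonances}, arXiv:1901.08282.
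\bibitem{Cazenave} T. Cazenave, \emph{Semilinear Schr\"odinger Equations}, Courant Lecture Notes \textbf{10}, AMS, 2003.
\bibitem{CH} X. Chen and J. Holmer, \emph{The rigorous derivation of the 2D cubic focusing NLS from quantum many-body evolution}, Int. Math. Res. Not. (2017).
\bibitem{Chong} J. Chong, \emph{Dynamics of large boson systems with attractive interaction and a derivation of the cubic focusing NLS in $\R^3$}, arXiv:1608.01615.
\bibitem{Cornish} S. L. Cornish, N. R. Claussen, J. L. Roberts, E. A. Cornell, and C. E. Wieman, \emph{Stable $^{85}$Rb Bose-Einstein condensates with widely tunable interactions}, Phys. Rev. Lett. \textbf{85} (2000).
\bibitem{Donley} E. A. Donley, N. R. Claussen, S. T. Thompson, and C. E. Wieman, \emph{Atom-molecule coherence in a Bose-Einstein condensate}, Nature \textbf{417} (2002).
\bibitem{DKH} P. D. Drummond, K. V. Kheruntsyan, and H. He, \emph{Coherent molecular solitons in Bose-Einstein condensates}, Phys. Rev. Lett. \textbf{81} (1998).
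\bibitem{Dyson} F. J. Dyson, \emph{Ground-state energy of a hard-sphere gas}, Phys. Rev. \textbf{106} (1957).
\bibitem{ESY} L. Erd\H{o}s, B. Schlein, and H.-T. Yau, \emph{Derivation of the Gross-Pitaevskii equation for the dynamics of Bose-Einstein condensate}, Ann. of Math. \textbf{172} (2010).
\bibitem{HOT} N. Hayashi, T. Ozawa, and K. Tanaka, \emph{On a system of nonlinear Schr\"odinger equations with quadratic interaction}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{30} (2013).
\bibitem{JP} M. Jeblick and P. Pickl, \emph{Derivation of the time dependent Gross-Pitaevskii equation for a class of non purely positive potentials}, arXiv:1801.04799.
\bibitem{KK} I. S. Kac and M. G. Krein, \emph{On the spectral functions of the string}, Amer. Math. Soc. Transl. (2) \textbf{103} (1974).
\bibitem{KB} T. K\"ohler and K. Burnett, \emph{A microscopic quantum dynamics approach to the dilute condensed Bose gas}, arXiv:cond-mat/0110594.
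\bibitem{KGB} T. K\"ohler, T. Gasenzer, and K. Burnett, \emph{Microscopic theory of atom-molecule oscillations in a Bose-Einstein condensate}, arXiv:cond-mat/0209100.
\bibitem{LNR} M. Lewin, P. T. Nam, and N. Rougerie, \emph{A note on 2D focusing many-boson systems}, arXiv:1509.09045.
\bibitem{LY} E. H. Lieb and J. Yngvason, \emph{Ground state energy of the low density Bose gas}, Phys. Rev. Lett. \textbf{80} (1998).
\bibitem{NN} P. T. Nam and M. Napi\'orkowski, \emph{Norm approximation for many-body quantum dynamics: focusing case in low dimensions}, arXiv:1710.09684.
\bibitem{Pickl} P. Pickl, \emph{Derivation of the time dependent Gross-Pitaevskii equation without positivity condition on the interaction}, J. Stat. Phys. \textbf{140} (2010).
\bibitem{Reichmann} L. Reichmann, \emph{Dynamics of two-dimensional Bose gases in the focusing case}, arXiv:2610.33212.
\bibitem{RS} I. Rodnianski and B. Schlein, \emph{Quantum fluctuations and rate of convergence towards mean field dynamics}, Comm. Math. Phys. \textbf{291} (2009).
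\bibitem{Timmermans} E. Timmermans, P. Tommasini, M. Hussein, and A. Kerman, \emph{Feshbach resonances in atomic Bose-Einstein condensates}, Phys. Rep. \textbf{315} (1999).
\bibitem{WE} E. P. Wigner and L. Eisenbud, \emph{Higher angular momenta and long range interaction in resonance reactions}, Phys. Rev. \textbf{72} (1947).
\bibitem{Zhang} Z. Zhang, S. Nagata, K.-X. Yao, and C. Chin, \emph{Many-body chemical reactions in a quantum degenerate gas}, Nature Physics \textbf{19} (2023).
\end{thebibliography}

\end{document}
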